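\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\bL}{\mathbf L}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Infinite spin diffusion constant via matrix products]
{The XXZ chain at irrational anisotropy:\\ infinite spin diffusion constant via matrix products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider spin transport at infinite temperature in the XXZ chain with anisotropy $\Delta=\cos\gamma$, where $\gamma/\pi$ is irrational. Ilievski \emph{et al.}~(2018) and Agrawal \emph{et al.}~(2020) predicted that for almost all such $\gamma$ the correction to ballistic transport is faster than diffusive. We prove this for every irrational $\gamma/\pi$: after the Drude weight is subtracted, the Green--Kubo integral with cutoff frequency $\lambda$ grows at least like $\lambda^{-1/3}$. We also determine the Drude weight and the ballistic scaling limit of the spin correlations. The proof uses a family of symmetries of the chain given by products of infinite matrices. Lower bounds come from reducing these matrices to Toeplitz form, and the matching upper bound on the Drude weight comes from their algebraic relations.
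\end{abstract}

\maketitle

{\footnotesize {\bf MSC classification:} Primary 82C10; Secondary 82C23, 82C70, 47B35.}

\section{Introduction}

In an integrable quantum chain a current need not decay. The part of its autocorrelation that survives forever is the Drude weight, and the time integral of the remainder is the diffusion constant. Conserved quantities bound the Drude weight from below~\cite{Maz}, but they do not tell us whether the bound is attained. As long as this is unknown, one does not know what to subtract, and the diffusion constant is out of reach. Our aim is to overcome this difficulty in a case where the diffusion constant has been predicted to be infinite.
\medskip

The model is the XXZ chain. Each site of $\Z$ carries a spin $\frac12$, neighbouring spins are exchanged with amplitude one, and their third components interact with strength $\Delta$. The third component of the total spin is conserved, and we study its transport at infinite temperature in the easy-plane regime $\Delta=\cos\gamma$, $0<\gamma<\pi$.
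\medskip

Transport in this regime depends on the arithmetic of $\gamma/\pi$. For rational $\gamma/\pi$, Prosen~\cite{P11} and Prosen and Ilievski~\cite{PI} built conserved quantities from products of finite matrices. They obtained a lower bound on the Drude weight which depends on the denominator of $\gamma/\pi$. Calculations with the thermodynamic Bethe ansatz indicate that this bound is exact~\cite{Z,ID}, see~\cite{RMP} for a survey. Ilievski, De Nardis, Medenjak and Prosen~\cite[note~68]{IDMP} suggested that the diffusion constant is infinite for almost every $\gamma$. Agrawal, Gopalakrishnan, Vasseur and Ware~\cite{AGVW} argued that the conjectured Drude weight forces this divergence. Using generalised hydrodynamics, they predicted that the conductivity at frequency $\omega$ grows like $\omega^{-1/2}$ for generic~$\gamma$.
\medskip

To our knowledge, neither the divergence nor the value of the Drude weight has been proved for any irrational $\gamma/\pi$. General lower bounds on diffusion constants are given in~\cite{P14,MKP,Doy}, but their evaluation for this model in~\cite{IDMP} relies on the thermodynamic Bethe ansatz. One obstacle to a direct approach is that the matrices of~\cite{P11,PI} become infinite when $\gamma/\pi$ is irrational.
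\medskip

Gonz\'alez Duhart, M\"orters and Zimmer~\cite{GMZ} faced a similar obstacle for the matrix product stationary state~\cite{DEHP} of an exclusion process. They obtained one inequality by passing to a weighted sequence space and using the Toeplitz structure of their infinite tridiagonal matrix. They obtained the reverse inequality from the algebraic relations of the matrix product. We also use a weighted space, and our argument for the XXZ chain has a similar division into two bounds. Here the weights $\sin^{-2}(k\gamma)$ turn the relevant tridiagonal matrix into a Toeplitz matrix. This gives an explicit conserved quantity $Q$ and shows that it has a heavy tail of long operators. The algebraic relations then show that $Q$ is the whole conserved part of the current. Since the current is local, its non-conserved part must cancel the tail of $Q$. Long operators take a long time to change their length, and the divergence follows.
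\medskip

Section~2 defines the model and states the result. Section~3 constructs the matrix products. Section~4 contains the lower bounds and Section~5 the upper bound on the Drude weight. In Section~6 we finish the proof and comment on what remains open.

\section{The easy-plane XXZ chain}

\subsection{Background}

Let $\sigma^1_x,\sigma^2_x,\sigma^3_x$ be the Pauli matrices at $x\in\Z$ and let $\sigma^\pm_x=\frac12(\sigma^1_x\pm i\sigma^2_x)$. A \emph{local observable} is a polynomial in these matrices. We write $\ip{O}{O'}$ for the normalised trace of $O^*O'$, and $\|\cdot\|$ for the associated norm. Put
\[
h_x=\sigma^+_x\sigma^-_{x+1}+\sigma^-_x\sigma^+_{x+1}+\tfrac{\Delta}{2}\sigma^3_x\sigma^3_{x+1},
\qquad \delta_xO=i[h_x,O],\qquad \delta=\sum_{x\in\Z}\delta_x .
\]
The time evolution is $O(t)=e^{t\delta}O$. We use two standard facts about a local observable $O$, see~\cite[Section~6.2]{BR} and~\cite{LR,BHV}.
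\begin{itemize}
\item[(F1)] The operator norm of $\delta^nO$ is at most $C_O^{n+1}n!$.
\item[(F2)] There is an absolute constant $v_0>0$ such that $O(t)$ differs from its normalised partial trace onto $[-n,n]$ by at most $C_Oe^{v_0|t|-n}$ in operator norm.
\end{itemize}
The spin satisfies the continuity equation
\begin{equation}\label{cont}
\delta\sigma^3_x=j_{x-1}-j_x,\qquad j_x=2i(\sigma^+_x\sigma^-_{x+1}-\sigma^-_x\sigma^+_{x+1}).
\end{equation}
The current autocorrelation $\Gamma(t)=\sum_x\ip{j_x}{j_0(t)}$ is real and positive definite, with $\Gamma(0)=2$. The \emph{Drude weight} and the \emph{Green--Kubo integral} are
\[
\cD=\lim_{t\to\infty}\frac1t\int_0^t\Gamma(u)\,du,
\qquad
\cL(\lambda)=\int_0^\infty e^{-\lambda t}\big(\Gamma(t)-\cD\big)\,dt .
\]
The \emph{spin diffusion constant} is $\lim_{\lambda\downarrow0}\cL(\lambda)$. In our normalisation the known bound at rational points reads as follows. We need it only for Corollary~\ref{popcorn}.

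\begin{teo}\cite{PI}\label{PIthm}
If $\gamma=\pi l/m$ with coprime integers $0<l<m$, then
\[
\cD\ge \frac{2\sin^2\gamma}{\sin^2(\pi/m)}\Big(1-\frac{m}{2\pi}\sin\frac{2\pi}{m}\Big).
\]
\end{teo}

\subsection{Main result}

\begin{teo}\label{main}
Let $\Delta=\cos\gamma$ with $0<\gamma<\pi$ and $\gamma/\pi$ irrational.
\begin{enumerate}
\item[(a)] The Drude weight is $\cD=\frac43\sin^2\gamma$.
\item[(b)] There is $c=c(\gamma)>0$ such that, for all $\lambda>0$ and all integers $m\ge1$,
\begin{equation}\label{mainbound}
\cL(\lambda)\ge c\,\min\Big\{\frac1{\lambda m^2},\ \frac{\lambda}{\sin^4(m\gamma)}\Big\}.
\end{equation}
In particular $\cL(\lambda)\ge c\pi^{-4}\lambda^{-1/3}$ for $0<\lambda\le1$, and the spin diffusion constant is infinite.
\item[(c)] For every real $\kappa\neq0$,
\[
\lim_{t\to\infty}\sum_{x\in\Z}e^{i\kappa x/t}\ip{\sigma^3_x}{\sigma^3_0(t)}=\frac{\sin(2\kappa\sin\gamma)}{2\kappa\sin\gamma}.
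\]
\end{enumerate}
\end{teo}

Part~(c) says that spin spreads with a velocity uniformly distributed on $[-2\sin\gamma,2\sin\gamma]$. The Drude weight is the variance of this distribution. By~\eqref{cont}, part~(b) says that the second moment $\sum_xx^2\ip{\sigma^3_x}{\sigma^3_0(t)}$ exceeds $\cD t^2$ by at least a multiple of $t^{4/3}$, in the sense of Laplace transforms.
\medskip

The exponent $\frac13$ holds for every irrational $\gamma/\pi$, but it is smaller than the value $\frac12$ predicted for generic $\gamma$, which we do not prove. The bound improves when $\gamma/\pi$ is well approximated by rationals. If $|\sin(m\gamma)|\le m^{-\varrho}$ for infinitely many $m$, then~\eqref{mainbound} gives $\cL(\lambda)\ge c\lambda^{-(2\varrho-1)/(2\varrho+1)}$ along $\lambda=m^{-1-2\varrho}$. For $\varrho>\frac32$ this exceeds the generic prediction.

\begin{cor}\label{popcorn}
The Drude weight is continuous at $\gamma\in(0,\pi)$ if and only if $\gamma/\pi$ is irrational.
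\end{cor}

Except in the proof of the corollary, $\gamma/\pi$ is irrational from now on. We put $q=e^{i\gamma}$, $q^{1/2}=e^{i\gamma/2}$ and $s_k=\sin(k\gamma)$, so that $s_k\ne0$ for $k\ne0$. Constants $c,C>0$ may depend on $\gamma$ and may change from line to line.

\section{Matrix product ansatz}

\subsection{Extensive observables}

We use a concrete version of the Hilbert space of extensive observables, compare~\cite{Doy}. A \emph{word} is a product of \emph{letters} $\sigma^3_x$, $\sqrt2\sigma^+_x$, $\sqrt2\sigma^-_x$ at finitely many distinct sites. The words form an orthonormal basis of the completion of the local observables. The \emph{charge} of a word is its number of letters $\sigma^+$ minus its number of letters $\sigma^-$.

Let $\cN$ be the closed span of the nonempty words of charge zero, and let $\tau$ be the shift to the right. Let $\cH$ be the Hilbert space whose orthonormal basis consists of the translation classes of these words. For $X\in\cN$, the words whose first (leftmost) letter is at $x$ define a vector $X_{[x]}\in\cH$. The Fourier series
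\[
\widehat X(p)=\sum_{x\in\Z}e^{ipx}X_{[x]}
\]
is a square integrable function with values in $\cH$. We call $X$ \emph{regular} if $\widehat X$ is continuous, and then put
\[
\|X\|_\infty=\max_p\|\widehat X(p)\|,\qquad [X]=\widehat X(0).
\]
The vector $[X]$ represents the formal sum $\sum_x\tau^xX$, and $[\tau X]=[X]$. By Fej\'er's theorem the local elements of $\cN$ are dense in the Banach space of regular elements. If the first letters of all words of $X$ lie in a set of $N$ sites, then $X$ is regular and $\|X\|_\infty\le\sqrt N\|X\|$.

\begin{lem}\label{induce}
Let $\Psi$ be a linear isometry of $\cN$ which commutes with $\tau$ and maps local elements to regular ones. Then $\Psi$ maps every regular $X$ to a regular element, and $\|\widehat{\Psi X}(p)\|=\|\widehat X(p)\|$ for all $p$. In particular, $\Psi[X]:=[\Psi X]$ defines an isometry of $\cH$.
\end{lem}

\begin{proof}
For local $X$ the continuous functions $\|\widehat{\Psi X}(p)\|^2$ and $\|\widehat X(p)\|^2$ have the same Fourier coefficients $\ip{\tau^xX}{X}$. The general case follows by density.
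\end{proof}

By (F2) the lemma applies to $e^{t\delta}$, and this group is strongly continuous for $\|\cdot\|_\infty$. We write $\delta$ for its generator on both $\cN$ and $\cH$. By (F1) and Nelson's theorem on analytic vectors, the local elements are a core in both spaces.

Let $P$ be the orthogonal projection onto the invariant vectors of $\cH$, and put $M=[\sigma^3_0]$ and $J=[j_0]$. Then $PM=M$ and $\Gamma(t)=\ip{J}{e^{t\delta}J}$. The spectral theorem gives
\begin{equation}\label{spectral}
\cD=\|PJ\|^2,\qquad \cL(\lambda)=\big\langle J-PJ,\ \lambda(\lambda^2-\delta^2)^{-1}(J-PJ)\big\rangle .
\end{equation}
For regular $X$ write $X^t=\frac1t\int_0^tX(u)\,du$. The mean ergodic theorem gives $[X^t]\to P[X]$ as $t\to\infty$. Since $t(\delta X)^t=X(t)-X$, we obtain
\begin{equation}\label{derivative}
P[\delta X]=0\qquad\text{whenever $X$ and $\delta X$ are regular.}
\end{equation}

\subsection{A family of symmetries}

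Let $U,V$ be the unitary generators of the rotation algebra, with $UV=qVU$. This algebra has a tracial state which vanishes on $U^mV^n$ unless $m=n=0$. We use it to extend $\ip{\cdot}{\cdot}$ to observables with coefficients in the rotation algebra. The unitary $W=q^{1/2}VU$ satisfies $UW=qWU$, and its powers are orthonormal.

For $-1<a<1$ put $\alpha=\sqrt{(1+a)/2}$, $\beta=\sqrt{(1-a)/2}$ and $\bar a=\sqrt{1-a^2}$. Define
\begin{equation}\label{lax}
L=\begin{pmatrix}\alpha U&-\beta q^{1/2}V\\ \beta q^{1/2}V^{-1}&\alpha U^{-1}\end{pmatrix}
=R(W)\,U^{\sigma^3},
\qquad
R(W)=\begin{pmatrix}\alpha&-\beta W\\ \beta W^{-1}&\alpha\end{pmatrix}.
\end{equation}
This is a Lax operator of the type studied in~\cite{BS,FV}, with parameters chosen so that it is unitary. We write $L_x$ when it acts at site $x$, and $D_x$ and $E_x$ for its diagonal and off-diagonal parts. The second form in~\eqref{lax} gives
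\begin{equation}\label{conj}
L_x\sigma^3_xL_x^*=a\sigma^3_x+\bar a(\sigma^+_xW+\sigma^-_xW^{-1}),
\qquad
L_xW^kL_x^*=\sum_{k'\in\Z}A_{kk'}(x)W^{k'},
\end{equation}
where $A(x)$ is the infinite tridiagonal matrix with entries
\[
A_{kk}(x)=\cos(k\gamma)+ias_k\sigma^3_x,\qquad A_{k,k\pm1}(x)=i\bar as_k\sigma^\pm_x .
\]
Up to conventions, these are the matrices of~\cite{P11,PI} without truncation. We add a superscript $a$ when the parameter has to be displayed.

The following telescoping relation is of the kind that underlies~\cite{Su,DEHP}.

\begin{lem}\label{telescope}
We have $\delta_x(L_{x+1}L_x)=s_1(E_{x+1}L_x-L_{x+1}E_x)$.
\end{lem}

\begin{proof}
For a function $g$ on $\{-1,1\}$ put $\tilde g(\epsilon)=\epsilon g(\epsilon)$. Multiplying Pauli matrices gives
\begin{equation}\label{bond}
\delta_x\big(\sigma^\pm_xg(\sigma^3_{x+1})\big)=\pm i\big(\Delta\,\sigma^\pm_x\tilde g(\sigma^3_{x+1})-\tilde g(\sigma^3_x)\sigma^\pm_{x+1}\big),
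\end{equation}
and the same formula with the two sites exchanged.

The product $D_{x+1}D_x$ is a function of $\sigma^3_x+\sigma^3_{x+1}$. The product $E_{x+1}E_x$ is a combination of $\sigma^\pm_x\sigma^\pm_{x+1}$ and $\sigma^+_x\sigma^-_{x+1}+\sigma^-_x\sigma^+_{x+1}$. Hence both commute with $h_x$. The terms containing $\sigma^\pm$ in $E_{x+1}D_x$ and in $D_{x+1}E_x$ are a common multiple of $V^{\pm1}X$ and $V^{\pm1}X'$ respectively, where
\[
X=U^{\sigma^3_x}\sigma^\pm_{x+1},\qquad X'=\sigma^\pm_x(q^{\pm1}U)^{\sigma^3_{x+1}} .
\]
By~\eqref{bond},
\[
\delta_x(X+X')=\pm i\sigma^3_x\big(\Delta-q^{\pm\sigma^3_x}\big)X\pm i\sigma^3_{x+1}\big(\Delta-q^{\mp\sigma^3_{x+1}}\big)X'=s_1(X-X').
\]
Both sides of the claim therefore equal $s_1(E_{x+1}D_x-D_{x+1}E_x)$.
\end{proof}

Inner products of matrix products are governed by $T_{ab}(k,k')=\ip{A^a_{kk'}}{A^b_{kk'}}$, that is,
\begin{equation}\label{T}
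T_{ab}(k,k)=1-(1-ab)s_k^2,\qquad T_{ab}(k,k\pm1)=\tfrac12\bar a\bar b\,s_k^2 .
\end{equation}
The matrix $T_{aa}$ is the transition matrix of a Markov chain whose jumps form a simple random walk absorbed at~$0$. This chain is absorbed almost surely, because $s_k\neq0$ for $k\neq0$.

Let $O\in\cN$ be supported in $[l,m]$. For $n\ge m$ put
\[
\bL_n=L_nL_{n-1}\cdots L_l,\qquad O^{(n)}=\bL_nO\bL_n^* .
\]
Decreasing $l$ does not change $O^{(n)}$. Move all powers of $U$ in $\bL_n$ to the right. This writes $\bL_n$ as a Laurent polynomial in $W$, whose values on the unit circle are unitary spin operators, times $U^{\sigma^3_l+\dots+\sigma^3_n}$. The last factor commutes with $O$. Hence
\[
O^{(n)}=\sum_kO^{(n)}_kW^k
\]
is a finite sum, and each $O^{(n)}_k$ is a traceless local observable of charge $k$.

\begin{prop}\label{Phi}
The limit $\Phi_aO=\lim_{n\to\infty}O^{(n)}$ exists and belongs to $\cN$. It extends to an isometry $\Phi_a$ of $\cN$ which commutes with $\tau$ and $e^{t\delta}$. Moreover, for $n\ge m$,
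\begin{equation}\label{cut}
\Phi_aO=\sum_kO^{(n)}_kw_{k,n+1},\qquad\text{where }\ w_{k,x}=\lim_{y\to\infty}\big(A(x)\cdots A(y)\big)_{k0}
\end{equation}
is a unit vector of charge $-k$. The first letters of all words of $\Phi_aO$ lie in $[l,m]$.
\end{prop}

\begin{proof}
By~\eqref{conj} we have $O^{(n+1)}_k=\sum_{k'}O^{(n)}_{k'}A_{k'k}(n+1)$. The terms are orthogonal, so
\begin{equation}\label{markov}
\|O^{(n+1)}_k\|^2=\sum_{k'}\|O^{(n)}_{k'}\|^2\,T_{aa}(k',k).
\end{equation}
Absorption gives $\sum_{k\ne0}\|O^{(n)}_k\|^2\to0$. The increments of $O^{(n)}_0$ are orthogonal, since their last letters are at different sites. Thus $O^{(n)}_0$ and $O^{(n)}$ converge to the same element of $\cN$, which has norm $\|O\|$. The same argument applies to $w_{k,x}$ and gives~\eqref{cut}. The claim about first letters follows from~\eqref{cut} with $n=m$, because the coefficients are traceless. The construction is translation covariant.

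It remains to treat the dynamics. Choose $l$ and $n$ so that $O$ is supported in $[l+1,n-1]$. Summing Lemma~\ref{telescope} gives
\[
(\delta_l+\dots+\delta_{n-1})\bL_n=G_n\bL_n-\bL_nG',\qquad G_n=s_1E_nL_n^*,\quad G'=s_1L_l^*E_l .
\]
The operator $G'$ commutes with $O$, and $O^{(n)}$ is supported in $[l+1,n]$. Therefore
\[
\delta O^{(n)}=(\delta O)^{(n)}+[G_n+ih_n,\,O^{(n)}].
\]
The operators $G_n+ih_n$ are uniformly bounded and commute with $O^{(n-1)}_0$. Since $\|O^{(n)}-O^{(n-1)}_0\|\to0$, the commutator tends to zero. Taking the coefficient of $W^0$, we get $\delta O^{(n)}_0\to\Phi_a\delta O$. As $\delta$ is closed, $\delta\Phi_aO=\Phi_a\delta O$. This holds on a core, so $\Phi_a$ commutes with $e^{t\delta}$.
\end{proof}

By Lemma~\ref{induce}, $\Phi_a$ induces an isometry of $\cH$, which commutes with $P$. We define the invariant vectors
\begin{equation}\label{YK}
Y_a=\Phi_aM=\big[a\sigma^3_0+\bar a(\sigma^+_0w_{1,1}+\sigma^-_0w_{-1,1})\big],
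\qquad K_a=\Phi_aPJ .
\end{equation}
By~\eqref{cont}, $K_a$ is the conserved part of the current of $Y_a$.

As $a\to1$ we have $L\to U^{\sigma^3}$, and as $a\to-1$ we have $L\to-iq^{1/2}V^{\sigma^3}\sigma^2$. Hence $j_0^{(1)}\to\pm j_0$, and~\eqref{cut} gives
\begin{equation}\label{ends}
K_a\to\pm PJ\qquad\text{as }a\to\pm1 .
\end{equation}

We can now describe the two bounds. For the \emph{lower bound} we compute the inner products of the $Y_a$ and project $J$ onto their average. For the \emph{upper bound} we follow the curve $a\mapsto K_a$ from $-PJ$ to $PJ$. We show that the squared norms of its increments are additive, and that a small increment is close to $-2a\sin\gamma$ times the corresponding increment of $Y_a$.

\section{Lower bounds: Toeplitz operators and weighted $\ell^2$ spaces}

\subsection{The conserved quantity}

By~\eqref{T}, the matrix $s_k^{-2}(1-T_{ab})(k,k')$, with $k,k'\ge1$, is a Toeplitz matrix with symbol
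\[
1-ab-\tfrac12\bar a\bar b\,(z+z^{-1}).
\]
For $a\le b$ the zeros of the symbol are $r$ and $1/r$, where
\[
r=\frac{(1+a)(1-b)}{\bar a\bar b}=\exp\big(-|\operatorname{artanh}b-\operatorname{artanh}a|\big).
\]
We use the last expression to define $r=r(a,b)$ for all $a,b$.

\begin{lem}\label{gram}
For $a,b\in(-1,1)$ and $k\in\Z$,
\[
\ip{w^a_{k,x}}{w^b_{k,x}}=r^{|k|},\qquad \ip{Y_a}{Y_b}=1-|a-b|,\qquad \ip{M}{Y_a}=a,\qquad \ip{J}{Y_a}=(1-a^2)s_1 .
\]
\end{lem}

\begin{proof}
Call the first inner product $g(k)$. Since $w_{k,x}=\sum_{k'}A_{kk'}(x)w_{k',x+1}$, we have $g=T_{ab}g$, with $g(0)=1$ and $|g|\le1$. After division by $s_k^2$ this becomes a recursion with constant coefficients on each half-line. Its only bounded solution is $r^{|k|}$.

For $a\le b$, formula~\eqref{YK} now gives $\ip{Y_a}{Y_b}=ab+\bar a\bar br=1+a-b$. The part of $Y_a$ consisting of words on at most two adjacent sites is $aM+\frac12\bar a^2s_1J$. This gives the last two identities.
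\end{proof}

Define the invariant vector
\[
Q=s_1\int_{-1}^1Y_a\,da .
\]
Lemma~\ref{gram} gives $\ip{J}{Q}=\|Q\|^2=\frac43s_1^2$. Hence $PJ-Q$ is orthogonal to $Q$, and
\begin{equation}\label{mazur}
\cD=\tfrac43s_1^2+\|PJ-Q\|^2 .
\end{equation}

\subsection{The tail}

The \emph{span} of a word is the distance between its first and last letters. Let $Q_{>n}$ be the part of $Q$ consisting of words of span greater than $n$.

\begin{prop}\label{tail}
Let $c_0=e^{-3}/2$. For every $m\ge1$ and every even $n$ with $0\le n\le c_0m/s_m^2$,
\[
\|Q_{>n}\|^2\ge c\,m^{-2}.
\]
\end{prop}

\begin{proof}
By~\eqref{YK},
\[
\|Q_{>n}\|^2=s_1^2\int_{-1}^1\!\int_{-1}^1\bar a\bar b\,t_n(a,b)\,da\,db,
\]
where $t_n(a,b)$ is the inner product of the parts of $w^a_{1,1}$ and $w^b_{1,1}$ whose last letter lies beyond $n$. We can compute it by summing over the position of the last letter, or by cutting at $n$ and using Lemma~\ref{gram}. This gives
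\begin{equation}\label{twoforms}
t_n(a,b)=T_{ab}(1,0)\sum_{i\ge n}T_{ab}^i(1,1)=\sum_{k\ge1}T_{ab}^n(1,k)\,r^k .
\end{equation}

The restriction of $T_{ab}$ to $k\ge1$ is symmetric on the weighted space with squared norm $\sum_{k\ge1}|f_k|^2s_k^{-2}$. Its absolute row sums are at most one, because $|ab|+\bar a\bar b\le1$. By the Schur test it is a contraction. Thus $T_{ab}^i(1+T_{ab})$ is a nonnegative operator for even $i$. Grouping the first sum in~\eqref{twoforms} in pairs shows that $t_n(a,b)\ge0$ for all $a,b$.

It therefore suffices to prove $t_n(a,b)\ge c/m$ for $a,b\in[0,\frac12]$ with $|a-b|\le1/m$. In this range $T_{ab}$ has nonnegative entries and $r^{-2m}\le e^3$. The matrix $T_{ab}(k,k')r^{k'-k}$ is the transition matrix of a birth and death chain on $\{0,1,\dots\}$ absorbed at~$0$. By~\eqref{twoforms}, $t_n(a,b)/r$ is the probability that this chain, started at $1$, survives for $n$ steps.

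The chain has scale function $\sum_{i=0}^{k-1}r^{-2i}$. Hence it reaches $m$ with probability at least $e^{-3}/m$. From $m-1$ it hits $0$ before $m$ with probability at most $e^3/m$. A step from $m$ to $m-1$ has probability at most $s_m^2$. Given that the chain reaches $m$, a union bound over the time of its last visit to $m$ shows that it is absorbed within $n$ further steps with probability at most $ne^3s_m^2/m\le\frac12$. Thus $t_n(a,b)\ge re^{-3}/(2m)$, as required.
\end{proof}

\section{Upper bound: An algebraic approach}

\subsection{Additivity of increments}

We first show that the symmetries commute. The change of variables in the proof is a form of the exchange map of Faddeev and Volkov~\cite{FV}.

\begin{prop}\label{commute}
For all $a,b\in(-1,1)$ we have $\Phi_a\Phi_b=\Phi_b\Phi_a$.
\end{prop}

\begin{proof}
Assume $a\neq b$. Build $L^a$ from $U,V$, and build $L^b$ from a second tensor factor with generators $U',V'$ and parameters $\alpha',\beta'$. By density, $\bL^a_nX(\bL^a_n)^*\to\Phi_aX$ for every $X\in\cN$ supported in $[l,\infty)$. Conjugation by a unitary is isometric, so for local $O,O'\in\cN$,
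\begin{equation}\label{twolayer}
\ip{O'}{\Phi_a\Phi_bO}=\lim_{n\to\infty}\big\langle O',\ \bL^a_n\bL^b_n\,O\,(\bL^a_n\bL^b_n)^*\big\rangle .
\end{equation}
Since $L^a_x$ and $L^b_y$ commute for $x\ne y$, we have $\bL^a_n\bL^b_n=(L^a_nL^b_n)\cdots(L^a_lL^b_l)$.

Put $X_1=UU'$, $X_2=VV'^{-1}$, $X_3=UV'$ and $z=qX_2X_1^{-1}$. Then $X_1$ and $X_2$ commute, $zX_3=VU'^{-1}$, and
\[
L^aL^b=\begin{pmatrix}\alpha\alpha'X_1-q\beta\beta'X_2&-q^{1/2}N\\ q^{1/2}N^*&\alpha\alpha'X_1^{-1}-q\beta\beta'X_2^{-1}\end{pmatrix},
\qquad N=(\alpha\beta'+\beta\alpha'z)X_3 .
\]
Exchanging $a$ and $b$ in this matrix amounts to replacing $X_3$ by
\[
X_3'=\frac{\beta\alpha'+\alpha\beta'z}{\alpha\beta'+\beta\alpha'z}\,X_3 .
\]
Since $\alpha\beta'\ne\beta\alpha'$, the fraction is a continuous function of modulus one on the unit circle. Hence $X_3'$ is unitary, and it commutes with $X_1$ and $X_2$ up to the same phases as $X_3$ does.

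For continuous $g$ and $k\neq0$ the trace of $g(X_1,X_2)X_3^k$ is zero, and so is the trace of $g(X_1,X_2)(X_3')^k$. It follows that $(X_1,X_2,X_3)$ and $(X_1,X_2,X_3')$ have the same joint moments. The right hand side of~\eqref{twolayer} is therefore symmetric in $a$ and~$b$.
\end{proof}

\begin{lem}\label{adjoint}
For all $X\in\cH$ we have $\ip{\Phi_aX}{M}=\ip{X}{Y_a}$.
\end{lem}

\begin{proof}
It is enough to take $X=[O]$ with $O$ local. The left hand side is $\sum_x\ip{\Phi_aO}{\sigma^3_x}$, and
\[
\ip{\Phi_aO}{\sigma^3_x}=\ip{O}{\bL_n^*\sigma^3_x\bL_n}
\]
as soon as $[l,n]$ contains $x$ and the support of $O$.

We have $L^*=R(\widetilde W)U^{-\sigma^3}$ with $\widetilde W=-U^{-1}WU^{-1}$. The nonzero powers of $\widetilde W$ have trace zero, and $U^{-1}\widetilde W=q^{-1}\widetilde WU^{-1}$. Thus~\eqref{conj} holds for $L^*$ and $\widetilde W$, with the matrix $\widetilde A$ obtained from $A$ by replacing $\gamma$ by $-\gamma$. Consequently $\ip{\Phi_aX}{M}=\ip{X}{\widetilde Y_a}$, where $\widetilde Y_a$ is defined as in~\eqref{YK}, but with products of $\widetilde A$ running to the left.

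For nonzero $k,k'$ the definitions give
\[
\widetilde A_{-k',-k}=\frac{s_{k'}}{s_k}A_{kk'} .
\]
These factors cancel along a path from $1$ to $1$. Hence the part of $\widetilde Y_a$ with first letter $\sigma^+_x$ and last letter $\sigma^-_y$ is
\[
i\bar a^2s_1\,\sigma^+_x\big(\widetilde A(y-1)\cdots\widetilde A(x+1)\big)_{-1,-1}\sigma^-_y
=i\bar a^2s_1\,\sigma^+_x\big(A(x+1)\cdots A(y-1)\big)_{11}\sigma^-_y .
\]
This is the corresponding part of $Y_a$. The words with first letter $\sigma^-$ are the adjoints of these, and the one-letter part is $aM$ in both cases. Thus $\widetilde Y_a=Y_a$.
\end{proof}

\begin{prop}\label{additive}
For $-1<a<b<1$,
\begin{equation}\label{product}
\Phi_aY_b=M-Y_b+Y_a,\qquad \Phi_aK_b=PJ-K_b+K_a .
\end{equation}
Consequently, with $f(a)=\operatorname{Re}\ip{PJ}{K_a}$,
\begin{equation}\label{incr}
\|K_b-K_a\|^2=2\big(f(b)-f(a)\big).
\end{equation}
\end{prop}

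\begin{proof}
By Proposition~\ref{commute}, $\Phi_aY_b=\Phi_bY_a$. The isometry property and Lemmas~\ref{gram} and~\ref{adjoint} give
\[
\ip{\Phi_aY_b}{Y_a}=b,\qquad \ip{\Phi_aY_b}{Y_b}=a,\qquad \ip{\Phi_aY_b}{M}=1-b+a .
\]
So $\Phi_aY_b$ and $M-Y_b+Y_a$ have inner product one. Both are unit vectors, the second by Lemma~\ref{gram}. Hence they are equal.

To pass to the currents, let $\Psi=\Phi_a\Phi_b-1+\Phi_b-\Phi_a$, and put $S=\Psi\sigma^3_0$ and $I=\Psi j_0$. These elements are regular, and we have just shown that $\widehat S(0)=0$. By~\eqref{cont}, $S(t)-S=t(\tau^{-1}-1)I^t$. Lemma~\ref{induce} then gives
\[
t\,|e^{-ip}-1|\,\|\widehat{I^t}(p)\|\le2\|\widehat S(p)\| .
\]
Therefore $\widehat{I^t}(\varepsilon/t)\to0$ as $t\to\infty$, for every $\varepsilon>0$.

On the other hand, let $X\in\cN$ be local. By (F2), $\widehat{X^t}$ is within uniform distance $o(1)$ of a trigonometric polynomial of degree at most $2v_0t$. Bernstein's inequality gives
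\[
\limsup_{t\to\infty}\big\|\widehat{X^t}(\varepsilon/t)-\widehat{X^t}(0)\big\|\le2v_0\varepsilon\|X\|_\infty .
\]
By density this holds for all regular $X$. Taking $X=I$ and letting $\varepsilon\downarrow0$, we obtain $P[I]=0$. This is the second identity in~\eqref{product}.

Its inner product with $K_a=\Phi_aPJ$ gives $\operatorname{Re}\ip{K_a}{K_b}=\cD+f(a)-f(b)$. Since $\|K_a\|^2=\|K_b\|^2=\cD$, formula~\eqref{incr} follows.
\end{proof}

\subsection{The velocity of an increment}

Fix $a\in(-1,1)$ and write $T=T_{aa}$ and $v=v(a)=-2as_1$. We will use the weight $|k|$, which is harmonic:
\begin{equation}\label{harmonic}
\sum_{k'}T(k,k')|k'|=|k|\qquad\text{for all }k\in\Z .
\end{equation}

Let $\varphi$ be a bounded real function on $\Z$, and put $\epsilon_k=\max_\pm|\varphi(k\pm1)-\varphi(k)|$. Let $\varphi_x$ be the operator which multiplies a word by $\varphi(k)$, where $k$ is the charge of its restriction to $(-\infty,x]$. It commutes with $\delta_y$ for $y\ne x$. Hence $[\delta,\varphi_x]=[\delta_x,\varphi_x]$ is bounded, and $\varphi_x$ preserves the domain of $\delta$. Define
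\[
\Theta_x=[\delta_x,\varphi_x]+v(\varphi_x-\varphi_{x-1}).
\]
Consider the block $B_{kk''}=(A(x)A(x+1))_{kk''}$, preceded by an observable of charge $k$ on the sites to the left of $x$. The operator $\Theta_x$ replaces it by an observable $B'_{kk''}$ on the same two sites and with the same charge.

\begin{lem}\label{block}
For every $k\in\Z$,
\[
\sum_{k''}|k''|\,\ip{B_{kk''}}{B'_{kk''}}=0,
\qquad
\sum_{k''}|k''|\,\|B'_{kk''}\|^2\le C\,\bar a^2s_k^2\,|k|\,\epsilon_k^2 .
\]
\end{lem}

\begin{proof}
Fix $k''$ and write $B=B_{kk''}=\sum_{k'}B^{k'}$, where $B^{k'}=A_{kk'}(x)A_{k'k''}(x+1)$. We claim that
\begin{equation}\label{flux}
\ip{B}{[\delta_x,\varphi_x]B}=-v\,T(k,k'')\big(\varphi(k'')-\varphi(k)\big).
\end{equation}
The left hand side equals $\sum_{k_1,k_2}(\varphi(k_2)-\varphi(k_1))\ip{B^{k_1}}{\delta_xB^{k_2}}$.

If $|k''-k|\ge2$, at most one $B^{k'}$ is nonzero, and both sides vanish. If $k''=k$, then $B^k$ is a function of $\sigma^3_x+\sigma^3_{x+1}$, so $\delta_xB^k=0$. Moreover $\delta_x$ is antisymmetric and changes the charge at $x$ by at most one. So both sides vanish again.

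If $k''=k\pm1$, the left hand side is $2(\varphi(k'')-\varphi(k))\operatorname{Re}\ip{B^k}{\delta_xB^{k''}}$. By~\eqref{bond},
\[
\ip{B^k}{\delta_xB^{k\pm1}}=\pm\tfrac12\bar a^2s_k^2\,a\big(\cos(k\gamma)\,s_{k\pm1}-s_k\cos((k\pm1)\gamma)\big)=as_1T(k,k\pm1).
\]
This proves~\eqref{flux}.

The second term of $\Theta_x$ contributes
\[
v\sum_{k',k''}T(k,k')T(k',k'')\,|k''|\,\big(\varphi(k')-\varphi(k)\big)
\]
to the first sum in the lemma. By~\eqref{harmonic} this cancels the contribution of~\eqref{flux}.

For the second sum, we may subtract the constant $\varphi(k)$ from $\varphi$. Thus $\Theta_x$ acts on the block with norm at most $C\epsilon_k$. It annihilates $A_{kk}(x)A_{kk}(x+1)$, and every other term $B^{k'}$ contains a factor $\bar as_k$. Finally, $|k''|\le3|k|$ when $k\neq0$, while all terms vanish when $k=0$.
\end{proof}

The next proof uses a logarithmic cutoff, as in arguments of Mermin--Wagner type. Here the cutoff is in the matrix index.

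\begin{prop}\label{velocity}
As $b\to a$,
\[
\big\|K_b-K_a-v(a)(Y_b-Y_a)\big\|^2=o(|b-a|).
\]
\end{prop}

\begin{proof}
Fix integers $m,n\ge2$. Choose $\varphi(0)=1$ and $\varphi(k)=(1-\log|k|/\log m)_+$ for $k\neq0$. Then $\varphi(\pm1)=1$ and
\begin{equation}\label{capacity}
\sum_k|k|\epsilon_k^2\le C/\log m .
\end{equation}

Put $S=(\Phi_b-\Phi_a)\sigma^3_0$ and $I=(\Phi_b-\Phi_a)j_0$, so that $\delta S=\tau^{-1}I-I$. Both are supported in $[0,\infty)$. Hence $\varphi_{-2}S=S$, $\varphi_{-1}I=I$ and $\Theta_{-1}S=\Theta_0S=0$. Let $X=\sum_{x=-1}^{n-1}\varphi_xS$. The first letters of $X$ and of $\delta X$ lie in a finite set, so both are regular. Using $\varphi_x\tau^{-1}=\tau^{-1}\varphi_{x+1}$ and summing the telescoping terms, we find
\[
[\delta X]=[Z]-[I-vS],\qquad\text{where }\ Z=\sum_{x=1}^{n-1}\Theta_xS+\varphi_nI-v\varphi_{n-1}S .
\]
By~\eqref{derivative}, $K_b-K_a-v(Y_b-Y_a)=P[Z]$. The first letters of $Z$ lie in $\{0,1\}$, so $\|P[Z]\|^2\le2\|Z\|^2$.

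We now expand $Z$ by~\eqref{cut}, cutting at $n$. Abbreviate $\sigma=\sigma^3_0$ and $j=j_0$. The coefficients $\sigma^{(n)}_k$ and $j^{(n)}_k$ depend smoothly on the parameter. Evaluating them at $a$, we get
\[
Z=\sum_kZ_k\,(w^b_{k,n+1}-w^a_{k,n+1})+O(|b-a|),
\]
where
\[
Z_k=\sum_{x=1}^{n-1}\Theta_x\sigma^{(n)}_k+\varphi(k)j^{(n)}_k-v\varphi_{n-1}\sigma^{(n)}_k .
\]
The terms with different $k$ are orthogonal. By Lemma~\ref{gram}, $\|w^b_{k,n+1}-w^a_{k,n+1}\|^2\le2|k||\log r|$. Therefore
\begin{equation}\label{limsup}
\limsup_{b\to a}\frac{\|K_b-K_a-v(Y_b-Y_a)\|^2}{|b-a|}\le\frac4{1-a^2}\sum_k|k|\,\|Z_k\|^2 .
\end{equation}

Write $\|\cdot\|_*$ for the weighted Hilbert seminorm on the right. By~\eqref{harmonic}, the last two terms of $Z_k$ have squared seminorms at most
\[
m\sum_{k\ne0}\|j^{(n)}_k\|^2\qquad\text{and}\qquad v^2m\sum_{k\ne0}\|\sigma^{(n-1)}_k\|^2 .
\]
By absorption these tend to zero as $n\to\infty$. For the remaining terms we use
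\[
\Theta_x\sigma^{(n)}_k=\sum_{k',k''}\sigma^{(x-1)}_{k'}\,B'_{k'k''}\,\big(A(x+2)\cdots A(n)\big)_{k''k}.
\]
Inner products of such expressions factorise over the three groups of sites, and the charges $k',k''$ must match. Summing the last factor against $|k|$ gives $|k''|$, by~\eqref{harmonic}.

If $y\le x-2$, then $\Theta_y\sigma^{(n)}$ has the same form, with a modified first factor and with $B$ in place of $B'$. The first part of Lemma~\ref{block} thus shows that $\Theta_y\sigma^{(n)}$ and $\Theta_x\sigma^{(n)}$ are orthogonal for $\|\cdot\|_*$. Its second part then gives
\[
\Big\|\sum_{x=1}^{n-1}\Theta_x\sigma^{(n)}\Big\|_*^2\le3\sum_{x=1}^{n-1}\|\Theta_x\sigma^{(n)}\|_*^2
\le C\sum_{k\neq0}|k|\epsilon_k^2\sum_{x\ge0}\bar a^2s_k^2\,\|\sigma^{(x)}_k\|^2 .
\]

By~\eqref{conj} and~\eqref{markov}, the inner sum is $\bar a^2/2$ times the expected number of jumps out of $k$ for the chain $T$ started at $\operatorname{sgn}k$. This number is the expected number of visits to $|k|$ of a simple random walk started at $1$ and absorbed at $0$, which equals~$2$. By~\eqref{capacity} the last display is at most $C/\log m$, uniformly in $n$. The left hand side of~\eqref{limsup} does not depend on $m$ or $n$. We let $n\to\infty$ and then $m\to\infty$.
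\end{proof}

\section{The conductivity}

The two bounds together identify the conserved part of the current.

\begin{cor}\label{projection}
We have $\cD=\frac43\sin^2\gamma$ and $PJ=Q$.
\end{cor}

\begin{proof}
Lemma~\ref{gram} gives $\|Y_b-Y_a\|^2=2|b-a|$. By Proposition~\ref{velocity} and~\eqref{incr}, the function $f$ is therefore differentiable on $(-1,1)$, with $f'(a)=v(a)^2$. By~\eqref{ends}, $f(a)\to\pm\cD$ as $a\to\pm1$. Hence
\[
2\cD=\int_{-1}^14a^2s_1^2\,da=\tfrac83s_1^2 .
\]
The second claim follows from~\eqref{mazur}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Part~(a) is contained in Corollary~\ref{projection}.
\smallskip

\emph{Part (b).} Let $\ell$ be the operator on $\cH$ which multiplies a word by its span. A nonzero commutator of $\sigma^i_x\sigma^i_{x+1}$ with a product of Pauli matrices adds or removes at most one letter, next to a site that remains occupied. So $\delta$ changes the span by at most one. The part of $\delta$ that increases the span comes from the two bonds just outside the word, and is bounded. By antisymmetry, so is the part that decreases it. Hence, for bounded $F$, the operator $F(\ell)$ preserves the domain of $\delta$, and
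\begin{equation}\label{commutator}
\big\|[\delta,F(\ell)]X\big\|\le C\|F^\sharp(\ell)X\|,\qquad F^\sharp(i)=\max_\pm|F(i\pm1)-F(i)| .
\end{equation}

For even $n\ge2$ choose $F(i)=\min\{1,(i-1)_+^2/n^2\}$. Then
\[
F^2\le F,\qquad (F^\sharp)^2\le Cn^{-2}(F+n^{-2}).
\]
Put $X=F(\ell)Q$ and $\mu=\ip{Q}{X}$. We have $\mu\ge\|Q_{>n}\|^2$ and $\mu\ge n^{-2}\|Q_{>1}\|^2$. Here $Q_{>1}\ne0$, by Proposition~\ref{tail} with large $m$. Since $\delta Q=0$, estimate~\eqref{commutator} gives
\[
\|X\|^2\le\mu,\qquad \|\delta X\|^2\le Cn^{-2}\mu .
\]

The current has span one, so $\ip{J}{X}=0$. By Corollary~\ref{projection}, $\ip{J-PJ}{X}=-\mu$. We now use the resolvent form of the Cauchy--Schwarz inequality, as is done for exclusion processes in~\cite{LQSY}. By~\eqref{spectral},
\[
\mu^2\le\cL(\lambda)\big(\lambda\|X\|^2+\lambda^{-1}\|\delta X\|^2\big)\le C\cL(\lambda)\,\mu\,\Big(\lambda+\frac1{\lambda n^2}\Big).
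\]
Thus $\cL(\lambda)\ge c\mu\min\{\lambda^{-1},\lambda n^2\}$.

If $c_0m/s_m^2\ge2$, let $n$ be the largest even integer not exceeding this number. Proposition~\ref{tail} gives $\mu\ge cm^{-2}$, and~\eqref{mainbound} follows. For the finitely many remaining $m$, take $n=2$ and decrease $c$.

Finally let $\lambda\le1$. By Dirichlet's approximation theorem there is an integer $1\le m\le\lambda^{-1/3}$ with $|s_m|\le\pi\lambda^{1/3}$. For this $m$, both terms of the minimum in~\eqref{mainbound} are at least $\pi^{-4}\lambda^{-1/3}$.
\smallskip

\emph{Part (c).} Put $\Phi_1=1$ and $Y_1=M$. By Lemma~\ref{gram}, the map $Y_a\mapsto\operatorname{sgn}(a-\cdot\,)$ identifies the closed span of the $Y_a$ with $L^2([-1,1],ds/2)$. Under this identification $M$ is the constant function $1$, and $Q$ is the function $v(s)=-2s\sin\gamma$. By~\eqref{product} and Proposition~\ref{commute}, $\Phi_a$ acts as multiplication by $\operatorname{sgn}(a-\cdot\,)$. Corollary~\ref{projection} thus gives $K_a=vY_a$.

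A step function $\psi$ with rational jump points is a unique linear combination of the $Y_a$, $-1<a\le1$. Let $S_\psi$ and $I_\psi$ be the same combinations of $\Phi_a\sigma^3_0$ and $\Phi_aj_0$. Then
\[
[S_\psi]=\psi,\qquad P[I_\psi]=v\psi,\qquad \delta S_\psi=(\tau^{-1}-1)I_\psi .
\]
For regular $X$ and $0\le u\le1$ put $g_t(X,u)=\ip{M}{\widehat{X(ut)}(\kappa/t)}$. We have $|g_t(X,u)|\le\|\widehat X(\kappa/t)\|$, which tends to $\|[X]\|$. Replacing $X$ by $X^{t_0}$ changes $\int_0^ug_t(X,u')\,du'$ by $O(t_0/t)$. Letting $t\to\infty$ and then $t_0\to\infty$, we obtain
\begin{equation}\label{replace}
\limsup_{t\to\infty}\Big|\int_0^ug_t(X,u')\,du'\Big|\le\|P[X]\| .
\end{equation}

The continuity equation gives $\partial_ug_t(S_\psi,u)=t(e^{-i\kappa/t}-1)g_t(I_\psi,u)$, which is bounded. So every sequence $t\to\infty$ has a subsequence along which $g_t(S_\psi,u)$ converges uniformly in $u$, for all such $\psi$. The limit $g(\psi,u)$ is linear in $\psi$ and bounded by $\|\psi\|$, so it extends to $L^2$.

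Apply~\eqref{replace} to $X=I_\psi-S_{\psi'}$, with step functions $\psi'$ approximating $v\psi$. This gives
\[
g(\psi,u)=\ip{1}{\psi}-i\kappa\int_0^ug(v\psi,u')\,du' ,
\]
first for step functions and then for all $\psi\in L^2$. As $v$ is bounded, iteration yields $g(1,1)=\frac12\int_{-1}^1e^{-i\kappa v(s)}\,ds$. This is the claimed limit, because $g_t(\sigma^3_0,1)$ is the sum in part~(c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{popcorn}]
For $0<x\le\pi/2$, strict concavity of the sine gives
\[
1-\frac{\sin2x}{2x}=\frac2x\int_0^x\sin^2u\,du>\frac23\sin^2x .
\]
By Theorem~\ref{PIthm}, $\cD>\frac43\sin^2\gamma$ when $\gamma/\pi$ is rational. Together with Theorem~\ref{main}(a), this shows that $\cD$ is discontinuous at these points and lower semicontinuous at the others.

By the spectral theorem, $\cD=\inf_{\lambda>0}\lambda\int_0^\infty e^{-\lambda t}\Gamma(t)\,dt$. For fixed $t$, $\Gamma(t)$ is continuous in $\gamma$ by (F2), and $|\Gamma(t)|\le2$. So $\cD$ is an infimum of continuous functions, and is upper semicontinuous everywhere.
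\end{proof}

We close with some comments. The gap between our exponent $\frac13$ and the predicted $\frac12$ appears to come from~\eqref{commutator}, which lets the two ends of a word separate at a speed of order one. For badly approximable $\gamma/\pi$, Proposition~\ref{tail} gives weight at least of order $m^{-2}$ to words of span at least of order $m^3$. Words of span $m^3$ resolve the parameter $a$, and hence the velocity $v(a)$, on the scale $1/m$. If their ends separated at speed $1/m$, they would relax in time $m^4$, and the exponent would be $\frac12$. This is only a heuristic. We also have no upper bound on $\cL(\lambda)$ beyond the trivial $o(1/\lambda)$.
\medskip

Irrationality enters through the absorption of the chain $T_{aa}$. For $\gamma=\pi l/m$ the chain can be trapped at $\pm m$, and $\Phi_a$ is no longer an isometry. Infinite temperature enters through the orthogonality of words and the invariance of the trace. It would be interesting to extend the method to Gibbs states at finite temperature.

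\end{document}
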